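\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\gr}{gr}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
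\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{Q}[subsection]{Question}
\numberwithin{equation}{subsection}

\begin{document}

\title{Murphy's law holds for Weierstrass strata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The moduli stack of pointed curves is stratified by the Weierstrass semigroup of the marked point, and for many semigroups the stratum is known to be well behaved. We prove that in general its geometry is arbitrary: every nonempty quasi-projective $\bZ$-scheme receives a smooth surjection with geometrically irreducible fibers from some stratum, and is even stably equivalent to that stratum. In particular, every singularity type of finite type over $\bZ$ appears. The semigroup may be taken to be symmetric and of any sufficiently large genus $g$, with a stratum of codimension $g+O(1)$.
\end{abstract}

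\maketitle

\section{Introduction}

\subsection{Weierstrass strata}
Let $P$ be a point on a smooth projective curve $C$ of genus $g$. The pole orders at $P$ of the regular functions on $C\setminus P$ form a numerical semigroup $S\subset\bZ_{\ge0}$ with $g$ gaps. Fixing $S$ defines a locally closed substack
\[
\sM_S\subset\sM_{g,1}
\]
of the moduli stack of pointed curves over $\bZ$, the \emph{Weierstrass stratum} of $S$ (see \S\ref{types} for its scheme structure). Hurwitz \cite{Hur93} asked which strata are nonempty; some are empty, by work of Buchweitz (see \cite{ES26} for the history and for the smallest example). We are concerned with the next problem, that of the geometry of a nonempty $\sM_S$. How many components can it have, and of what dimensions (cf.~\cite[Question 2.2]{Pfl18})? Must it be reduced, and how singular can it be? We show that there are no restrictions on the number of components, on the differences between their dimensions, or on the singularities.

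\subsection{Earlier results on the geometry of the strata}\label{known}
Pinkham \cite[13.9]{Pin74} described $\sM_S$ by means of the deformations of negative weight of the monomial curve of $S$. St\"ohr \cite{Sto93} gave an explicit construction for \emph{symmetric} $S$, that is, for those $S$ for which $2g-1$ is a gap. If the monomial curve is a complete intersection, then the stratum is open in a weighted projective space, see \cite{CM22}. In genus at most $6$ all the strata are irreducible, and all but possibly two are stably rational \cite{Bul14}. In genus $7$ their dimensions are known \cite{Ste22}.

For arbitrary $g$, the general results concern codimension less than $g$. Eisenbud and Harris \cite{EH87}, and in greater generality Pflueger \cite{Pfl18}, constructed components of the expected dimension in this range. Pflueger conjectured \cite[Conjecture 1.5]{Pfl18} that if a stratum has a component of codimension less than $g$, then all of its components have the expected dimension. In higher codimension, he found strata with two irreducible components of different dimensions \cite{Pfl21}.

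In the terminology of Vakil \cite{Vak06}, a \emph{singularity type} is a class of pointed schemes for the equivalence relation generated by smooth morphisms, and a moduli problem satisfies \emph{Murphy's law} if every singularity type of finite type over $\bZ$ appears on it. Vakil proved this law for many moduli problems, including the Hilbert scheme of smooth curves in projective space. His results do not cover the $\sM_S$, whose objects carry no embedding or line bundle as a part of the data.

\subsection{Stable equivalence}\label{stable}
To state our result, we call a morphism of algebraic stacks $\sW\to\sX$ \emph{elementary} if $\sW$ is a fiberwise dense open substack of a torsor under a vector bundle of constant rank on $\sX$. For instance, $\bG_m$-torsors are elementary. A \emph{tower} is a finite composition of elementary morphisms. A morphism $\sX\to\sY$ is a \emph{stable equivalence} if there is a tower $\sW\to\sX$ whose composition with it is also a tower.

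A stable equivalence is smooth and surjective, of constant relative dimension, and has geometrically irreducible fibers. Hence, after any base change, it induces bijections on the sets of irreducible and of connected components. Stable equivalences $\sX\to\sY\to\sZ$ compose: if $\sW$ and $\sW'$ witness the two arrows, then $\sW\times_\sY\sW'$ witnesses the composition.

\begin{thm}\label{main}
Let $V$ be a nonempty quasi-projective $\bZ$-scheme. There is an integer $\kappa$ such that for every sufficiently large $g$ there are a symmetric numerical semigroup $S$ of genus $g$ and a stable equivalence
\[
\sM_S\to V \qquad\text{of relative dimension}\qquad 2g-\kappa.
\]
\end{thm}

\begin{cor}\label{main-cor}
The following hold, even if one only allows symmetric semigroups.
\begin{enumerate}[label={\upshape(\alph*)}]
\item Weierstrass strata satisfy Murphy's law.
\item For any $d_1,\dots,d_n\in\bZ_{\ge0}$, there are an $S$ and an $N$ such that, over every field, $\sM_S$ is smooth and has $n$ connected components, of dimensions $N+d_1,\dots,N+d_n$.
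\item For any $n\ge2$, there is an $S$ such that, over every field, $\sM_S$ is irreducible and nowhere reduced, of generic multiplicity $n$.
\end{enumerate}
\end{cor}

\begin{proof}
Take $V$ to be an affine scheme with the given singularity, $\bigsqcup_i\bA^{d_i}_\bZ$, and $\Spec\bZ[x]/(x^n)$, respectively.
\end{proof}

The morphism $(\sM_S)_{\mathrm{red}}\to V_{\mathrm{red}}$ is also smooth, so the singularities do not disappear if one gives the strata their reduced structure. Moreover, $\sM_{g,1}$ has relative dimension $3g-2$, so for a fixed $V$ our strata have codimension $g+O(1)$. Thus, each of these phenomena occurs at a bounded distance from the range covered by the conjecture recalled in \S\ref{known}.

\subsection{The shape of the construction}
As in \cite{Vak06}, we start from Mn\"ev's universality theorem \cite{Mne88}, in the scheme-theoretic form due to Lafforgue \cite{Laf03}, and we use branched covers to remove auxiliary data. In \S\ref{points} we place a plane configuration of points $x_i$ on a complete intersection curve, in such a way that the configuration is recorded by the pole orders of the sections of the line bundles $\cO(-\sum_{i\in J}x_i)$. By the criterion of \S\ref{double}, these line bundles may be traded, one at a time, for double covers without changing the moduli stack up to stable equivalence. When none is left, the stack is a Weierstrass stratum. One more double cover makes the semigroup symmetric in \S\ref{symmetric}.

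The idea that a semigroup whose odd elements are all large forces the curve to be a double cover comes from the work of St\"ohr and Torres \cite{Tor94}, and so does the semigroup used in \S\ref{symmetric}. What we need is a version of this that holds over nonreduced bases, includes characteristic $2$, and keeps track of line bundles and their tensor products.

Our semigroups are far from being \emph{primitive}, that is, from having all their gaps below twice their least positive element. This suggests the following question.

\begin{Q}
Does Murphy's law hold for the strata of primitive semigroups?
\end{Q}

\subsection{Notation and conventions}
Our stacks are locally of finite type over $\bZ$, so we test them on Noetherian rings $R$, which we localize whenever we wish to trivialize an invertible $R$-module. A \emph{pointed curve} $(C,P)$ over $R$ is a smooth projective relative curve with geometrically connected fibers, together with a section. Its relative canonical bundle is $\omega$. Filtrations are increasing, exhaustive, indexed by $\bZ$, and zero in sufficiently negative degrees. For $\Sigma\subset\bZ$, we set
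\[
2\Sigma:=\{2n\mid n\in\Sigma\}\qquad\text{and}\qquad R[\Sigma]:=\textstyle\bigoplus_{n\in\Sigma}Ru^n\subset R[u^{\pm1}].
\]

\section{Trading a line bundle for a double cover}\label{double}

\subsection{The type of a line bundle}\label{types}
Let $\Sigma\subset\bZ$ be bounded below and contain all large integers. A line bundle $\cM$ on a pointed curve $(C,P)$ over $R$ has \emph{type} $\Sigma$ if, for every $n\in\bZ$,
\[
H^1(C,\cM(nP))\quad\text{is locally free of rank}\quad\#\{m\in\bZ\setminus\Sigma\mid m>n\}.
\]
In this case the $H^0(C,\cM(nP))$ are also locally free and commute with base change. Since they vanish for $n\ll0$, their ranks are $\#\{m\in\Sigma\mid m\le n\}$. In particular, the degree of $\cM$ is determined by $\Sigma$ and the genus. Once the degree is fixed, only finitely many $n$ matter, so the Fitting ideals of the $H^1$ show that having type $\Sigma$ is a locally closed condition. The stratum $\sM_S\subset\sM_{g,1}$ is, by definition, the locus where $\cO_C$ has type $S$.

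More generally, let $E$ be a finite set and let $\Sigma_\bullet=(\Sigma_J)_{J\subset E}$ be a family of sets as above. We let $\sP(\Sigma_\bullet)$ be the algebraic stack of tuples $(C,P,(\cM_i)_{i\in E})$ such that
\[
\cM_J:=\textstyle\bigotimes_{i\in J}\cM_i\quad\text{has type}\quad\Sigma_J\quad\text{for every}\quad J\subset E.
\]
For $E=\emptyset$ this is a Weierstrass stratum. The following theorem reduces the general case to this one.

\begin{thm}\label{crit}
Suppose that $\sP(\Sigma_\bullet)\neq\emptyset$ and fix an $e\in E$. For an integer $q$, set
\[
\Sigma'_J:=2\Sigma_J\cup\bigl(2q-1+2\Sigma_{J\cup\{e\}}\bigr)\qquad\text{for}\qquad J\subset E\setminus\{e\}.
\]
If $q$ is large enough, then $\Sigma'_\emptyset$ is a numerical semigroup and there is a stable equivalence
\[
\rho\colon\sP(\Sigma'_\bullet)\to\sP(\Sigma_\bullet).
\]
Its relative dimension is $2g'-5g+2$, where $g$ and $g'$ are the genera of $\Sigma_\emptyset$ and $\Sigma'_\emptyset$.
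\end{thm}

The proof uses two lemmas on filtered modules. For a line bundle $\cM$ on $(C,P)$, we filter
\[
M:=\Gamma(C\setminus P,\cM)\qquad\text{by}\qquad M_{\le n}:=H^0(C,\cM(nP)).
\]
After we trivialize $\cO(P)|_P$ and $\cM|_P$, leading coefficients embed $\gr M$ into $R[u^{\pm1}]$. The first lemma is a form of Pinkham's construction \cite[\S13]{Pin74}.

\begin{lemma}\label{rees}
Let $T$ be a numerical semigroup and let $\Sigma$ be as in \S\ref{types}.
\begin{enumerate}[label={\upshape(\alph*)}]
\item\label{rees-a} A line bundle $\cM$ has type $\Sigma$ if and only if $\gr M=R[\Sigma]$.
\item\label{rees-b} A smooth filtered $R$-algebra $A$ with $\gr A\cong R[T]$ is the filtered algebra $\Gamma(C\setminus P,\cO_C)$ of a canonically determined $(C,P)\in\sM_T(R)$.
\item\label{rees-c} For such an $A$, if $\Sigma+T\subset\Sigma$, then a filtered $A$-module $M$ with $\gr M\cong R[\Sigma]$ as a graded $R[T]$-module comes from a canonically determined line bundle of type $\Sigma$ on $C$.
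\end{enumerate}
\end{lemma}

\begin{proof}
For \ref{rees-a}, we use the exact sequences
\[
0\to M_{\le n-1}\to M_{\le n}\to R\to H^1(\cM((n-1)P))\to H^1(\cM(nP))\to0.
\]
If $\gr M=R[\Sigma]$, then the last surjection has kernel $0$ for $n\in\Sigma$ and $R$ for $n\notin\Sigma$, so descending induction on $n$ shows that $\cM$ has type $\Sigma$. Conversely, if $\cM$ has type $\Sigma$, then this kernel is $0$ for $n\in\Sigma$ and is invertible for $n\notin\Sigma$. A surjection from $R$ onto an invertible module is injective, so $\gr M=R[\Sigma]$.

For \ref{rees-b}, let $\widetilde A:=\bigoplus_nA_{\le n}$ and let $h$ be the element $1$ placed in degree $1$. Then $h$ is a nonzerodivisor, $\widetilde A/(h)\cong R[T]$, and $\widetilde A$ is a finitely generated $R$-algebra that is free as an $R$-module. Thus, $C:=\Proj\widetilde A$ is projective and flat. Its geometric fibers are integral curves because $k[T]$ is a one-dimensional domain for every field $k$. It is the union of $\Spec A$ and the section $P:=\{h=0\}=\Proj R[T]$. For large $n$, the ratio of homogeneous lifts of $u^{n+1}$ and $u^n$ is a unit of degree $1$ near $P$. Hence $P$ is a relative effective Cartier divisor with $\cO(P)=\cO(1)$, so $C$ is smooth along $P$ (whether or not $A$ is smooth). An element of $A_{\le n}$ gives a section of $\cO(nP)$ whose restriction to $P$ is its class in $\gr_nA$, so the given filtration is the one by pole order. Since $\cO(P)$ is ample, every pointed curve is recovered from its filtered algebra in this way.

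For \ref{rees-c}, the graded $\widetilde A$-module $\bigoplus_nM_{\le n}$ defines an $R$-flat coherent sheaf on $C$. Its fibers are torsion-free of rank one because the same holds for the $k[T]$-modules $k[\Sigma]$. Since $C$ is smooth, this sheaf is a line bundle, and we conclude as in \ref{rees-b}.
\end{proof}

Fix generators $a_1,\dots,a_m$ of $T$. If $\Sigma+T\subset\Sigma$, then $\bZ[\Sigma]$ is a finitely generated graded module over $\bZ[Z_1,\dots,Z_m]$, where $Z_\nu$ acts as $u^{a_\nu}$. We say that an integer $c\ge\max_\nu a_\nu$ \emph{bounds} $\Sigma$ if this module has a presentation with generators and relations in degrees $\le c$. Every large $c$ does.

\begin{lemma}\label{lift}
Suppose that $c$ bounds $T$ and $\Sigma$. Let $B$ be a filtered $R$-algebra and let $N$ be a filtered $B$-module with $\gr B=R[T']$ and $\gr N=R[\Sigma']$, where $T'\supset2T$ and $\Sigma'\supset2\Sigma$, and where both inclusions are equalities in degrees $\le2c$. Let $A\subset B$ be the subalgebra generated by $B_{\le2c}$, and let $M\subset N$ be the $A$-submodule generated by $N_{\le2c}$. Then, for the induced filtrations,
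\[
\gr A=R[2T]\qquad\text{and}\qquad\gr M=R[2\Sigma].
\]
In particular, the formation of $A$ and $M$ commutes with base change.
\end{lemma}

\begin{proof}
The claim about $A$ is the case $N=B$ of the claim about $M$. Choose $z_\nu\in B$ with leading terms $u^{2a_\nu}$. Monomials in the $z_\nu$ span $B_{\le2c}$, so $A=R[z_1,\dots,z_m]$.

Choose a graded free $R[Z_1,\dots,Z_m]$-module $F$ and a surjection $F\to R[\Sigma]$ such that both $F$ and the kernel $K$ are generated in degrees $\le c$. Let $Z_\nu$ act on $N$ by $z_\nu$. By lifting the images of a basis, we obtain a linear map $\phi\colon F\to N$ with $\phi(F_{\le n})\subset N_{\le2n}$ that induces $F\to R[\Sigma]\cong R[2\Sigma]$ on leading terms. By the assumption on $\Sigma'$, we have $\phi(F_{\le n})=N_{\le2n}$ for $n\le c$. Hence $\phi(F)=M$ and $\gr M\supset R[2\Sigma]$.

If $r\in K$ is homogeneous of degree $n\le c$, then
\[
\phi(r)\in N_{\le2n-1}=N_{\le2n-2}=\phi(F_{\le n-1}),
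\]
so $r$ is the leading form of an element of $\ker\phi$. Such $r$ generate $K$, so the same holds for every homogeneous element of $K$. Now write a nonzero element of $M$ as $\phi(f)$ with $f$ of least possible degree $n$. By what we have just seen, the leading form of $f$ is not in $K$. Therefore, $n\in\Sigma$ and $\phi(f)$ has degree exactly $2n$. This proves that $\gr M\subset R[2\Sigma]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
Since $\sP(\Sigma_\bullet)\ne\emptyset$, the set $T:=\Sigma_\emptyset$ is a numerical semigroup and $\Sigma_J+T\subset\Sigma_J$ for every $J$. Let $d_i$ be the degree of $\cM_i$ on $\sP(\Sigma_\bullet)$, and choose a $c$ that bounds all the $\Sigma_J$. We assume that
\begin{equation}\label{q-large}
q-d_e\ge2g+1\qquad\text{and}\qquad2q-1+2\min\Sigma_J>2c\quad\text{for every }J\subset E.
\end{equation}

\emph{Step 1: constructing double covers.}
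Let $(C,P)$ be a pointed curve of genus $g$ over $R$, equipped with line bundles $\cM_i$ of degrees $d_i$ for $i\in E$. Set $\cL:=\cM_e^{-1}(qP)$. By \eqref{q-large}, the pairs
\[
(a,b)\in H^0(C,\cL(-P))\oplus H^0(C,\cL^2(-P))
\]
are the sections of a vector bundle on $\Spec R$ whose formation commutes with base change. Such a pair defines a double cover
\[
\pi\colon X_{a,b}\to C,\qquad X_{a,b}:=\{y^2+ay+b=0\},
\]
inside the total space of $\cL$, with a section $Q$ given by $y=0$ over $P$. We call $(a,b)$ \emph{admissible} if $X_{a,b}$ is smooth over $R$. This is an open condition because $X_{a,b}$ is proper and flat.

Admissible pairs are fiberwise dense. Indeed, suppose that $R$ is an algebraically closed field. Then $\cL(-P)$ is globally generated and $\cL^2(-P)$ is very ample. Smoothness at $Q$ means that $b$ generates $\cL^2(-P)$ at $P$, which holds for a general $b$. In local coordinates, being singular at a given point $(x,y_0)$ with $x\ne P$ means that
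\[
2y_0+a(x)=0,\qquad y_0^2+a(x)y_0+b(x)=0,\qquad a'(x)y_0+b'(x)=0.
\]
In every characteristic these are three independent affine conditions on $(a,b)$, whereas $(x,y_0)$ varies in a surface.

For an admissible pair over any $R$, the section $y$ is a local equation of $Q$ and $\pi^*P=2Q$. In particular, the geometric fibers of $X_{a,b}$ are connected. For $J\subset E\setminus\{e\}$, we have
\[
\Gamma(X_{a,b}\setminus Q,\pi^*\cM_J)=\Gamma(C\setminus P,\cM_J)\oplus\Gamma(C\setminus P,\cM_{J\cup\{e\}})\cdot y.
\]
A section with a pole of order $n$ at $P$ contributes a pole of order $2n$ at $Q$ in the first summand, and of order $2n+2q-1$ in the second. Its leading coefficient changes only by a unit. These orders have different parities, so Lemma \ref{rees}~\ref{rees-a} gives
\begin{equation}\label{iff}
\pi^*\cM_J\text{ has type }\Sigma'_J\iff\cM_J\text{ and }\cM_{J\cup\{e\}}\text{ have types }\Sigma_J\text{ and }\Sigma_{J\cup\{e\}}.
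\end{equation}
Let $\sW$ be the stack of objects of $\sP(\Sigma_\bullet)$ equipped with an admissible pair. We have shown that $\sW\to\sP(\Sigma_\bullet)$ is elementary, and that $(X_{a,b},Q,(\pi^*\cM_i)_{i\ne e})$ defines a morphism $\sW\to\sP(\Sigma'_\bullet)$. Since $\sW\ne\emptyset$, it follows that $\Sigma'_\emptyset$ is a numerical semigroup, that its genus is
\begin{equation}\label{genus}
g'=2g-1+q-d_e,
\end{equation}
and that the $i$-th line bundle on $\sP(\Sigma'_\bullet)$ has degree $2d_i$.

\emph{Step 2: recovering the base curve.}
Let $(X,Q,(\cN_i)_{i\ne e})$ be any object of $\sP(\Sigma'_\bullet)(R)$, set $B:=\Gamma(X\setminus Q,\cO_X)$, and let $A\subset B$ be the subalgebra generated by $B_{\le2c}$. By \eqref{q-large}, Lemma \ref{lift} applies, so $\gr A=R[2T]$. In particular, $A$ is flat and of finite type, and its formation commutes with base change.

To see that $A$ is smooth, we may therefore assume that $R$ is an algebraically closed field. A nonzero $f\in B\cap\operatorname{Frac}(A)$ has an even pole order, which must lie in $2T$. We may thus lower this order by subtracting an element of $A$. By induction, $A=B\cap\operatorname{Frac}(A)$, so $A$ inherits normality from $B$ and is smooth.

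Returning to a general $R$, we halve the degrees in $A$ and obtain a $(C,P)\in\sM_T(R)$ from Lemma \ref{rees}~\ref{rees-b}. The inclusion
\[
\textstyle\bigoplus_nH^0(C,\cO(nP))\subset\bigoplus_nH^0(X,\cO(2nQ))
\]
is finite because $\gr B$ is finite over $\gr A$. It defines a finite morphism $\pi\colon X\to C$ with $\pi^*P=2Q$. By the fibral criterion of flatness, $\pi$ is locally free, necessarily of degree $2$.

\emph{Step 3: recovering the line bundles.}
For $i\ne e$, let $M_i\subset\Gamma(X\setminus Q,\cN_i)$ be the $A$-submodule generated by the sections of pole order $\le2c$. By Lemmas \ref{lift} and \ref{rees}~\ref{rees-c}, it comes from a line bundle $\cM_i$ on $C$ of type $\Sigma_{\{i\}}$, and so of degree $d_i$. The inclusion of $M_i$ gives a map $\pi^*\cM_i\to\cN_i$ over $X\setminus Q$. This inclusion carries a section that generates $\cM_i(nP)$ along $P$ to one that generates $\cN_i(2nQ)$ along $Q$, so the map extends to $X$ and is an isomorphism near $Q$. Both line bundles have degree $2d_i$, so $\pi^*\cM_i\cong\cN_i$.

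We define line bundles $\cL$ and $\cM_e$ on $C$ by
\[
\cL^{-1}:=(\pi_*\cO_X)/\cO_C\qquad\text{and}\qquad\cM_e:=\cL^{-1}(qP).
\]
Comparing Euler characteristics and using \eqref{genus}, we find that $\deg\cM_e=d_e$. There is an exact sequence
\[
0\to\cL(-P)\to\pi_*\bigl((\pi^*\cL)(-Q)\bigr)\to\cO_C\to0.
\]
Since $H^1(C,\cL(-P))=0$, the sections $y\in H^0(X,(\pi^*\cL)(-Q))$ that lift $1$ form a torsor under $H^0(C,\cL(-P))$. For such a $y$, we have $\pi_*\cO_X=\cO_C\oplus\cL^{-1}y$, so $y^2+ay+b=0$ for unique $a\in H^0(C,\cL)$ and $b\in H^0(C,\cL^2)$. Since $y^2$ vanishes on $2Q=\pi^*P$, both $a$ and $b$ vanish on $P$. Thus, $(a,b)$ is admissible and $X=X_{a,b}$. By \eqref{iff}, the tuple $(C,P,(\cM_i)_{i\in E})$ lies in $\sP(\Sigma_\bullet)$. This tuple depends on no choices and its formation commutes with base change, so we have defined the morphism $\rho$.

\emph{Step 4: conclusion.}
Suppose that we apply Steps 2 and 3 to an $X_{a,b}$ from Step 1. By \eqref{q-large}, the sections of $\cO$ and of the $\pi^*\cM_i$ of pole order $\le2c$ come from $C$, and by the choice of $c$ they generate the algebra $\Gamma(C\setminus P,\cO_C)$ and the modules $\Gamma(C\setminus P,\cM_i)$. We therefore recover the original $(C,P,(\cM_i)_{i\in E})$, and the tautological $y$ gives back $(a,b)$. Hence the two constructions identify $\sW$ with the stack of objects of $\sP(\Sigma'_\bullet)$ equipped with a section $y$ as in Step 3.

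In particular, $\sW\to\sP(\Sigma'_\bullet)$ is a torsor under a vector bundle, and its composition with $\rho$ is the elementary morphism of Step 1. So $\rho$ is a stable equivalence. By \eqref{genus}, its relative dimension is
\[
h^0(\cL^2(-P))=2(q-d_e)-g=2g'-5g+2.\qedhere
\]
\end{proof}

Applying Theorem \ref{crit} once for each element of $E$, we obtain the following.

\begin{cor}\label{all}
If $\sP(\Sigma_\bullet)\ne\emptyset$, then there are a numerical semigroup $S$ and a stable equivalence $\sM_S\to\sP(\Sigma_\bullet)$. \qed
\end{cor}

In the applications, we will recognize line bundles from their types by means of duality.

\begin{lemma}\label{dual}
Let $(C,P)\in\sM_T(R)$ be of genus $g\ge1$, and set $\Sigma^*:=\{n\in\bZ\mid1-n\notin\Sigma\}$.
\begin{enumerate}[label={\upshape(\alph*)}]
\item\label{dual-a} If $\cM$ has type $\Sigma$, then $\omega\otimes\cM^{-1}$ has type $\Sigma^*$.
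\item\label{dual-b} A line bundle has type $T^*$ if and only if it is isomorphic to $\omega$ locally on $\Spec R$.
\item\label{dual-c} If $T$ is symmetric and $\cM$ has type $T\setminus\{0\}$, then $H^0(C,\cM^{-1})$ is invertible and commutes with base change. Any generator of it identifies $\cM$ with $\cO(-x)$ for a section $x$ disjoint from $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
In \ref{dual-a}, the cohomology of $\cM(-nP)$ is locally free, so $H^1(\omega\otimes\cM^{-1}(nP))$ is dual to $H^0(\cM(-nP))$. It is therefore locally free of rank $\#\{m\in\Sigma\mid m\le-n\}=\#\{m\notin\Sigma^*\mid m>n\}$.

By \ref{dual-a}, claim \ref{dual-b} amounts to saying that a line bundle of type $T$ is trivial locally on $\Spec R$. This holds because such a bundle has degree $0$ and, locally, a section that is nonzero on every fiber.

In \ref{dual-c}, symmetry means that $T^*=T-(2g-2)$, which is the type of $\cO((2g-2)P)$. By \ref{dual-b}, this bundle is locally isomorphic to $\omega$. Hence, by \ref{dual-a}, the type of $\cM^{-1}$ is
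\[
(T\setminus\{0\})^*+(2g-2)=T\cup\{2g-1\}.
\]
So $\cM^{-1}$ has degree $1$, its $H^0$ is invertible and commutes with base change, and $\cM^{-1}(-P)$ has no nonzero section on any fiber. We let $x$ be the zero divisor of a generator.
\end{proof}

\section{Every scheme is stably equivalent to a Weierstrass stratum}\label{points}

We fix a nonempty quasi-projective $\bZ$-scheme $V$. By Corollary \ref{all}, our task is to find a $\Sigma_\bullet$ with a stable equivalence $\sP(\Sigma_\bullet)\to V$. We first replace $V$ by a space of plane configurations.

\subsection{The choice of a matroid}\label{matroid}
Let $\fM$ be a simple matroid of rank $3$. A \emph{realization} of $\fM$ over $R$ is a family of $R$-points of $\bP^2$, indexed by the elements of $\fM$, such that the determinant of every dependent triple vanishes and that of every independent triple is invertible. Suppose that $\fM$ comes with a \emph{frame}, that is, with four elements any three of which are independent. We let $\Conf(\fM)$ be the scheme of realizations that send the frame to the standard one. The scheme of all realizations is then $\Conf(\fM)\times\PGL_3$.

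We use the following form of Mn\"ev's theorem \cite[Th\'eor\`eme I.14]{Laf03}: for every nonempty affine scheme $V'$ of finite type over $\bZ$, there are an $\fM$ and an $N$ such that $\Conf(\fM)$ is isomorphic to an open subscheme of $V'\times\bA^N$ that surjects onto $V'$. By the Jouanolou--Thomason device \cite[4.4]{Wei89}, some torsor $V'\to V$ under a vector bundle is an affine scheme. By adding trivial summands over the connected components of $V$, we make the rank constant. We thus obtain a tower $\Conf(\fM)\to V$.

We will need a matroid $\fN$ with the following additional property:
\begin{equation}\label{sep}
\text{for any two elements, some line with at least three elements contains exactly one of them.}
\end{equation}
To obtain it, let $p_1,\dots,p_n$ be the elements of $\fM$, and adjoin new elements $o,q_1,\dots,q_n$. Let the dependent triples of $\fN$ be those of $\fM$, the $\{o,p_i,q_i\}$, and the $\{q_i,q_j,q_k\}$. The lines $\{o,p_i,q_i\}$ and $\{q_1,\dots,q_n\}$ verify \eqref{sep}.

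To extend a realization of $\fM$ to $\fN$ is to choose a point $o$ that avoids the lines $p_ip_j$, and then a line $\ell$ that avoids $o$ and the points $op_i\cap p_jp_k$. The remaining points are $q_i=\ell\cap op_i$. The point $o$ lies in the affine plane $\bP^2\setminus p_1p_2$, and $\ell$ lies in the affine plane of lines that avoid $p_1$. In both cases the conditions are open and fiberwise dense. Keeping the frame of $\fM$, we therefore have towers
\begin{equation}\label{conf}
\Conf(\fN)\to\Conf(\fM)\to V.
\end{equation}
We let $E$ be the underlying set of $\fN$ and set $r:=\#E$. We call $J\subset E$ \emph{collinear} if $\#J\ge3$ and $J$ has rank $2$.

\subsection{The choice of the base curves}\label{base}
Set $d:=8r$ and let $T$ be the numerical semigroup generated by
\[
a_\nu:=d^{\,r-\nu}(d+1)^{\nu-1}\qquad\text{for}\qquad1\le\nu\le r.
\]
Since $(1+1/d)^{r-1}<2$, we have $a_r<2a_1$. Thus, the $r+1$ smallest elements of $T$ are $a_0:=0,a_1,\dots,a_r$.

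Give the variable $Z_\nu$ the weight $a_\nu$, and call a monomial \emph{standard} if its exponents of $Z_2,\dots,Z_r$ are less than $d$. The sums $\sum_{\nu\ge2}e_\nu a_\nu$ with $0\le e_\nu<d$ are distinct modulo $a_1=d^{r-1}$, and $da_{\nu+1}=(d+1)a_\nu$. Hence every $t\in T$ is the weight of a unique standard monomial $Z^{(t)}$, and
\[
\bZ[T]=\bZ[Z_1,\dots,Z_r]/(Z_{\nu+1}^d-Z_\nu^{d+1})_{1\le\nu<r}.
\]
This is a complete intersection, so $T$ is symmetric.

Over any $R$, the displayed binomials form a regular sequence, since each is monic in a new variable. Therefore, for any polynomials of the form
\begin{equation}\label{eqs}
h_\nu=Z_{\nu+1}^d-Z_\nu^{d+1}+\sum_{t\in T,\ t<da_{\nu+1}}c_{\nu,t}Z^{(t)},\qquad c_{\nu,t}\in R,\quad1\le\nu<r,
\end{equation}
the algebra $R[Z_1,\dots,Z_r]/(h_1,\dots,h_{r-1})$, filtered by weight, has associated graded $R[T]$. If it is smooth, then Lemma \ref{rees}~\ref{rees-b} turns it into an object of $\sM_T(R)$. By the proof of that lemma, its spectrum always has a projective flat compactification that is smooth at infinity, so smoothness is an open condition on the $c_{\nu,t}$.

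Conversely, let $(C,P)\in\sM_T(R)$ and $A:=\Gamma(C\setminus P,\cO_C)$. By \emph{coordinates} on $(C,P)$ we mean a generator $u$ of $\cO(P)|_P$ together with elements $z_\nu\in A_{\le a_\nu}$ with leading terms $u^{a_\nu}$, for $1\le\nu\le r$. Note that $u$ is determined by the $z_\nu$. The standard monomials in the $z_\nu$ form a basis of $A$, so the coordinates present $A$ by unique equations \eqref{eqs}. Thus, objects of $\sM_T$ with coordinates are the same as systems \eqref{eqs} that define a smooth curve. Choosing coordinates is a tower over $\sM_T$: it is a $\bG_m$-torsor followed by a torsor under $\bigoplus_\nu A_{\le a_\nu-1}$.

\subsection{The choice of $\Sigma_\bullet$}\label{sigma}
For $J\subset E$ with $j$ elements, we set $\Sigma_J:=T\setminus\Lambda_J$, where
\[
\Lambda_J:=\begin{cases}\{a_0,a_1,a_3,\dots,a_j\}&\text{if $J$ is collinear,}\\ \{a_0,a_1,\dots,a_{j-1}\}&\text{otherwise.}\end{cases}
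\]
In both cases $\#\Lambda_J=j$. In particular, $\Sigma_\emptyset=T$ and $\Sigma_{\{i\}}=T\setminus\{0\}$.

\begin{thm}\label{universal}
For $\Sigma_\bullet$ of \S\ref{sigma}, there is a stable equivalence $\sP(\Sigma_\bullet)\to\Conf(\fN)$. Consequently, there are a numerical semigroup $S$ of positive genus and a stable equivalence $\sM_S\to V$.
\end{thm}

\begin{proof}
The second claim follows from the first, Corollary \ref{all}, and \eqref{conf}.

Let $\sC$ be the stack of tuples $(C,P,(x_i)_{i\in E})$, where the $x_i$ are sections disjoint from $P$, such that for every $J\subset E$
\[
\cO(-D_J)\quad\text{has type}\quad\Sigma_J,\qquad\text{where}\quad D_J:=\textstyle\sum_{i\in J}x_i.
\]
By Lemma \ref{dual}~\ref{dual-c}, the morphism $\sC\to\sP(\Sigma_\bullet)$ given by $\cM_i:=\cO(-x_i)$ is a $\bG_m^r$-torsor.

On $\sC$, the sections $x_i$ are pairwise disjoint. Indeed, suppose that $x_i=x_j$ on some geometric fiber, with $i\ne j$. By \eqref{sep}, there are $k,l\notin\{i,j\}$ such that exactly one of $\{i,k,l\}$ and $\{j,k,l\}$ is collinear. One line bundle would then have two different types.

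Next, we describe $\sC$ in coordinates. Let $(C,P)\in\sM_T(R)$ have coordinates $z_1,\dots,z_r$, set $z_0:=1$, and let $x_i$ be pairwise disjoint sections of $C\setminus P=\Spec A$. By Lemma \ref{rees}~\ref{rees-a}, the bundle $\cO(-D_J)$ has type $\Sigma_J$ if and only if the ideal of $D_J$ in $A$ has associated graded $R[T\setminus\Lambda_J]$. In terms of the basis $(z^{(t)})_{t\in T}$ of $A$, this means that
\begin{itemize}
\item the $z^{(t)}$ with $t\in\Lambda_J$ restrict to a basis of $\Gamma(D_J,\cO)=R^J$, and
\item every other $z^{(t)}$ restricts to a combination of those $z^{(t')}$ with $t'\in\Lambda_J$ and $t'<t$.
\end{itemize}
Given the first condition, the second is automatic for $t>\max\Lambda_J$. It thus only concerns $t=a_2$ for a collinear $J$. For $\#J=2$, the first condition says that the two values of $z_1$ differ by a unit. Given this, the second condition for a collinear $J$ says that the determinants of the triples of points $(1:z_1(x_i):z_2(x_i))$ with $i\in J$ vanish. Altogether, the tuple lies in $\sC$ if and only if
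\begin{enumerate}[label={\upshape(\roman*)}]
\item\label{c-i} the points $(1:z_1(x_i):z_2(x_i))$ realize $\fN$, and $z_1(x_i)-z_1(x_j)\in R^\times$ for $i\ne j$; and
\item\label{c-ii} $\det\bigl(z_\nu(x_i)\bigr)_{i\in J,\,a_\nu\in\Lambda_J}\in R^\times$ for every $J\subset E$.
\end{enumerate}
In particular, the images of the $x_i$ in the $\bP^2$-bundle associated to $H^0(C,\cO(a_2P))$ realize $\fN$, and the frame trivializes this bundle. The resulting point of $\Conf(\fN)$ depends only on $(C,P,(\cM_i)_{i\in E})$, so we obtain a morphism $\sP(\Sigma_\bullet)\to\Conf(\fN)$.

Let $\sW$ be the stack of objects of $\sC$ with coordinates. By \S\ref{base}, the morphism $\sW\to\sP(\Sigma_\bullet)$ is a tower. Moreover, $\sW$ parametrizes points $x_i\in\bA^r$ that satisfy \ref{c-i} and \ref{c-ii}, together with a system \eqref{eqs} that defines a smooth curve through them. It remains to show that $\sW\to\Conf(\fN)$ is a tower, which we do by choosing these data in three stages.

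First, we choose the coordinates $z_1(x_i)$ and $z_2(x_i)$. This amounts to choosing an element of $\PGL_3$ that moves the given realization into one as in \ref{c-i}, which is an open and fiberwise dense condition. Since $(1:0:0)$ must be moved off the line at infinity, a fixed matrix entry must be invertible. So these elements form a fiberwise dense open of $\bA^8$.

Second, we choose the $z_\nu(x_i)$ for $\nu\ge3$, subject to \ref{c-ii}. In each matrix of \ref{c-ii}, the columns with $\nu\le2$ are independent on every fiber by \ref{c-i}, and the entries of the remaining columns are distinct free variables. So \ref{c-ii} defines a fiberwise dense open of an affine space.

Third, we choose the $h_\nu$. A monomial of ordinary degree at most $2r+1$ is standard, and its weight is at most $(2r+1)a_r<da_1$. It may therefore appear in every $h_\nu$ with an arbitrary coefficient. Over an algebraically closed field, polynomials of degree at most $2r+1$ take arbitrary values and first derivatives at any $r+1$ distinct points of $\bA^r$. Hence the systems \eqref{eqs} that vanish at the $x_i$ form a torsor under a vector bundle.

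On a geometric fiber of this torsor, the $(r-1)\times r$ Jacobian matrix at each $x_i$ is arbitrary, so a general curve is smooth at the $x_i$. At any other point of $\bA^r$, both the values of the $h_\nu$ and the Jacobian matrix are arbitrary. Being a singular point of the curve is thus a condition of codimension $(r-1)+2>r$. So the smooth curves form a fiberwise dense open of the torsor, and the third stage is elementary too.
\end{proof}

\section{The semigroup may be taken to be symmetric}\label{symmetric}

To finish, we apply Theorem \ref{crit} once more, this time to the canonical bundle.

\subsection{The choice of the semigroup}\label{ST}
Let $S_0$ be a numerical semigroup of genus $g_0\ge1$ with $\sM_{S_0}\ne\emptyset$. For a large integer $g$, we set
\[
S:=2S_0\cup\{2g-1-2n\mid n\in\bZ\setminus S_0\}.
\]
An integer $m$ lies in $S$ if and only if $2g-1-m$ does not. This is the construction by which St\"ohr and Torres produced symmetric semigroups with empty strata \cite[Scholium 3.5]{Tor94}.

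\begin{thm}\label{sym}
For every large enough $g$, the set $S$ of \S\ref{ST} is a symmetric numerical semigroup of genus $g$, and there is a stable equivalence $\sM_S\to\sM_{S_0}$ of relative dimension $2g-5g_0+1$.
\end{thm}

\begin{proof}
Let $E:=\{e\}$, $\Sigma_\emptyset:=S_0$, and $\Sigma_{\{e\}}:=S_0^*$. By Lemma \ref{dual}~\ref{dual-b}, the morphism
\[
\sM_{S_0}\to\sP(\Sigma_\bullet),\qquad(C,P)\mapsto(C,P,\omega),
\]
is a $\bG_m$-torsor. Its composition with the forgetful morphism $\sP(\Sigma_\bullet)\to\sM_{S_0}$ is the identity, so the forgetful morphism is a stable equivalence of relative dimension $-1$.

We now apply Theorem \ref{crit} with $q:=g-1$. Since
\[
2q-1+2S_0^*=\{2g-3+2(1-n)\mid n\notin S_0\},
\]
we have $\Sigma'_\emptyset=S$. Thus, $S$ is a numerical semigroup, and by \S\ref{ST} it is symmetric of genus $g$. Theorem \ref{crit} also gives a stable equivalence $\sM_S\to\sP(\Sigma_\bullet)$ of relative dimension $2g-5g_0+2$, which we compose with the forgetful morphism.
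\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{universal}, there is a stable equivalence $\sM_{S_0}\to V$ for some $S_0$ of genus $g_0\ge1$. Let $\delta$ be its relative dimension. We compose it with the stable equivalence of Theorem \ref{sym} and set $\kappa:=5g_0-1-\delta$.
\end{proof}

\begin{thebibliography}{Mne88}

\bibitem[Bul14]{Bul14} E.~M.~Bullock, \emph{Irreducibility and stable rationality of the loci of curves of genus at most six with a marked Weierstrass point}, Proc. Amer. Math. Soc. \textbf{142} (2014), 1121--1132.

\bibitem[CM22]{CM22} A.~Contiero and S.~Mazzini, \emph{Local complete intersections and Weierstrass points}, arXiv:2203.05013 (2022).

\bibitem[EH87]{EH87} D.~Eisenbud and J.~Harris, \emph{Existence, decomposition, and limits of certain Weierstrass points}, Invent. Math. \textbf{87} (1987), 495--515.

\bibitem[ES26]{ES26} D.~Eisenbud and F.-O.~Schreyer, \emph{Minimal non-Weierstrass semigroups}, arXiv:2603.00780 (2026).

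\bibitem[Hur93]{Hur93} A.~Hurwitz, \emph{\"Uber algebraische Gebilde mit eindeutigen Transformationen in sich}, Math. Ann. \textbf{41} (1893), 403--442.

\bibitem[Laf03]{Laf03} L.~Lafforgue, \emph{Chirurgie des grassmanniennes}, CRM Monograph Series 19, Amer. Math. Soc., 2003.

\bibitem[Mn\"e88]{Mne88} N.~E.~Mn\"ev, \emph{The universality theorems on the classification problem of configuration varieties and convex polytopes varieties}, Topology and geometry---Rohlin Seminar, Lecture Notes in Math. 1346, Springer, 1988, 527--543.

\bibitem[Pfl18]{Pfl18} N.~Pflueger, \emph{On nonprimitive Weierstrass points}, Algebra Number Theory \textbf{12} (2018), 1923--1947.

\bibitem[Pfl21]{Pfl21} N.~Pflueger, \emph{Weierstrass semigroups on Castelnuovo curves}, J. Algebra \textbf{582} (2021), 117--135.

\bibitem[Pin74]{Pin74} H.~C.~Pinkham, \emph{Deformations of algebraic varieties with $G_m$ action}, Ast\'erisque \textbf{20} (1974).

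\bibitem[Ste22]{Ste22} J.~Stevens, \emph{The dimension of the moduli space of pointed algebraic curves of low genus}, arXiv:2202.09687 (2022).

\bibitem[St\"o93]{Sto93} K.-O.~St\"ohr, \emph{On the moduli spaces of Gorenstein curves with symmetric Weierstrass semigroups}, J. Reine Angew. Math. \textbf{441} (1993), 189--213.

\bibitem[Tor94]{Tor94} F.~Torres, \emph{Weierstrass points and double coverings of curves. With application: symmetric numerical semigroups which cannot be realized as Weierstrass semigroups}, Manuscripta Math. \textbf{83} (1994), 39--58.

\bibitem[Vak06]{Vak06} R.~Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. \textbf{164} (2006), 569--590.

\bibitem[Wei89]{Wei89} C.~A.~Weibel, \emph{Homotopy algebraic $K$-theory}, Algebraic $K$-theory and algebraic number theory, Contemp. Math. 83, Amer. Math. Soc., 1989, 461--488.

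\end{thebibliography}

\end{document}
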